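\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\db}{\partial_{\bar z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ang}[1]{\langle#1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[A Runge theorem for minimal surfaces of fixed genus]{A Runge theorem for minimal surfaces of fixed genus in high codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a $C^2$-dense set of quarter-pinched metrics on $S^n$, $n\ge5$, we prove that every minimal immersion of a proper open subset of a closed oriented surface $\Sigma$ is a smooth limit of minimal embeddings of $\Sigma$ itself. In particular, embedded minimal two-spheres are dense for a $C^2$-generic quarter-pinched metric.
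\end{abstract}

\maketitle

\section{Introduction}

The parametrized approach to minimal surfaces allows one to choose the topology of the domain in advance, whatever the codimension. In this way Sacks and Uhlenbeck \cite{SU} found a branched minimal two-sphere in every closed manifold whose universal cover is not contractible. For a general closed oriented surface $\Sigma$, the viscosity method of Rivi\`ere \cite{Ri} and the multiplicity one theorem of Pigati and Rivi\`ere \cite{PR} realize min-max widths by branched minimal surfaces of genus at most that of $\Sigma$. Pigati and Rivi\`ere also proposed to bring Gromov's volume spectrum into this theory, in order to obtain infinitely many minimal surfaces, and asked how much genus its sweepouts require.

In codimension one, the volume spectrum led Irie, Marques and Neves \cite{IMN} to the generic density of minimal hypersurfaces. In higher codimension, after the existence theorem of Cheng and Zhou \cite{CZ} in dimensions four and five, Nguyen \cite{Ng} recently proved that closed minimal surfaces are generically dense. His genus bound depends on the number of parameters, which has to tend to infinity. For fixed topology, Morse theory gives finitely many minimal spheres of low index under pinching assumptions \cite{MR}, but we know of no published density theorem.

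This paper shows that, in positive curvature, no genus is needed for density. In fact a much stronger approximation property holds.

\begin{definition}
A metric on $M$ has the \emph{Runge property} if, for every closed connected oriented surface $\Sigma$ and every open set $\Sigma'\subsetneq\Sigma$, each minimal immersion $\Sigma'\to M$ is a limit in $C^\infty_{loc}(\Sigma')$ of minimal embeddings $\Sigma\to M$.
\end{definition}

\begin{thm}\label{main}
Let $g$ be a smooth metric on $S^n$, $n\ge5$, whose sectional curvature is positive and pointwise strictly quarter-pinched. Every $C^2$-neighborhood of $g$ contains a nonempty $C^\infty$-open set of metrics in which the Runge property is residual. If $g$ is round, the same holds for every $C^\infty$-neighborhood.
\end{thm}

The approximating surfaces are \emph{closed} and have \emph{no additional handles}: for instance, every minimal disk is a limit of pieces of embedded minimal spheres. A perturbation of the metric is necessary. Minimal spheres in a round sphere have vanishing quartic differential \cite{Ca}, so they cannot approximate a piece of the Clifford torus.

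Theorem \ref{main} follows from two more general statements. The terminology is fixed in Section \ref{notation}.

\begin{thm}\label{three}
Let $g$ be a metric of positive sectional curvature on $S^n$, $n\ge5$. Let $X_0,X_1,Y$ be prime minimal spheres with distinct images, and assume that there are $3n-2$ distinct points, four in $X_0\cap X_1$ and the others in $X_1\cap Y$. Then every $C^\infty$-neighborhood of $g$ contains a nonempty open set of metrics in which the Runge property is residual.
\end{thm}

\begin{thm}\label{seed}
If a metric on $S^n$, $n\ge5$, has an unstable prime minimal sphere, then it is a $C^2$-limit of smooth metrics having three spheres as in Theorem \ref{three}.
\end{thm}

The main idea is that spheres which almost intersect can be joined by necks along any finite tree. Adding a leaf far from the root moves the root by an exponentially small amount, but there are exponentially many leaves to choose from. As a result, the tangent planes of the roots are dense in an open set. A surface which fails to be minimal only where its tangent planes lie in this set can be made minimal by attaching many trees, whose necks balance its mean curvature. Such surfaces can be attached to others in turn, and positive curvature forces the process to reach every tangent plane.

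Several ingredients have ancestors elsewhere. Cancelling an error by grafting many bubbles goes back to Taubes \cite{Ta}. It gave Runge theorems for instantons \cite{Do} and pseudo-holomorphic maps \cite{Go}, and it parallels the combs of \cite{KMM}. There the bubbles come in continuous families, whereas minimal spheres are generically isolated; our substitute is inspired by the blenders of Bonatti and D\'iaz \cite{BD}. The necks are modeled on the catenoids of Hoffman and Osserman \cite{HO}. For Theorem \ref{seed} we borrow from the linearized doubling of Kapouleas and McGrath \cite{KM} and from its electrostatic interpretation by Chu and Stern \cite{CS}.

Sections \ref{background} and \ref{necks} set up the equations, and Section \ref{core} is the heart of the argument. Theorems \ref{three} and \ref{seed} are proved in Sections \ref{runge} and \ref{crossing}, where we also deduce a closing lemma.

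\begin{corollary}\label{dense}
For a residual set of strictly quarter-pinched $C^2$ metrics on $S^n$, $n\ge5$, and for every $\Sigma$, the tangent planes of minimal embeddings of $\Sigma$ are dense in the Grassmann bundle.
\end{corollary}

We do not prove density in the $C^\infty$ topology near an arbitrary metric; the loss occurs only in Theorem \ref{seed}. The method also leaves out the dimensions $n=3,4$ and gives no bound on area or Morse index.

\section{Notation}\label{notation}

\begin{itemize}
\item We write $M=S^n$, $n\ge5$. The bundle of unoriented $2$-planes, of dimension $3n-4$, is denoted $\Gr$, and $\gamma_u$ is the lift to $\Gr$ of an immersion $u$.

\item We identify the complement of a point of $M$ with $\R^n$. In a holomorphic coordinate, the tension and the Hopf differential of a map are
\[ \T(v):=\Delta v+\Gamma(v)(\nabla v,\nabla v),\qquad \varphi(v):=\ang{v_z,v_z}. \]
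The tension is regarded as a density, and
\begin{equation}\label{hopf} 2\db\varphi(v)=\ang{\T(v),v_z}. \end{equation}
On spheres we only use M\"obius coordinates. We call $P_v$ the projection onto the normal space of $v$. The symbol $\|\cdot\|$ denotes the $W^{2,4}$-norm for maps and the $L^4$-norm for densities.

\item Given a conformal immersion $u$ of $S^2$, we fix a six-dimensional space $Z$ of smooth densities which is dual to the space of holomorphic vector fields $V$ under $\int\ang{\zeta,du(V)}$. Its elements are supported in a small disk, away from all necks.

\item A \emph{minimal sphere} is a conformal minimal immersion of $S^2$. It is \emph{prime} if it is somewhere injective, or doubly covers a somewhere injective immersion of $\R P^2$. Its Jacobi operator on $S^2$ is $L=-\Delta^\perp+\cdots$. The sphere is \emph{unstable} if $L$ has a negative eigenvalue, and \emph{nondegenerate} if $L$ is invertible. In the latter case $\G(x,y)$ is the kernel of $2\pi L^{-1}$. With $r=\dist(x,y)$, we have $\G=\log(1/r)+O(1)$ and $\nabla\G=O(1/r)$.

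\item \emph{Unique continuation} refers to Aronszajn's theorem \cite{Ar}: a solution of $|\Delta\xi|\le C(|\xi|+|\nabla\xi|)$ on a connected surface is zero if it vanishes to infinite order at a point, or on a set of positive measure. Thus two minimal disks meeting in a set of positive area share an open set. A point of a union of surfaces is \emph{free} if the union is a single embedded sheet near it. For finitely many prime minimal surfaces with distinct images, free points are dense.

\item We fix a radial cutoff $\chi$, supported in $\{|z|<1\}$ and equal to $1$ on $\{|z|\le\frac12\}$.
\end{itemize}

Until the last step of the proof of Theorem \ref{three}, all closed domains are spheres.

\section{Background on immersions with normal tension}\label{background}

By \eqref{hopf}, an immersion of $S^2$ whose tension is normal is conformal. We will use the tension as a control.

\begin{lemma}[surjectivity with a localized force]\label{flex}
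Let $u:S^2\to\R^n$ be a smooth conformal immersion and $F_0:=\T(u)$. Let $\Omega\supseteq\supp F_0$ be open and nonempty, and let $y_1,\dots,y_k$ be distinct points. There is a finite-dimensional space $\mathcal F$ of smooth normal densities, compactly supported in $\Omega\setminus\{y_i\}$, such that
\[ \mathcal N:W^{2,4}\times\mathcal F\times Z\to L^4,\qquad \mathcal N(v,F,\zeta):=\T(v)-P_v(F_0+F)-\zeta \]
has surjective differential at $(u,0,0)$. On its kernel, the normal $1$-jets of the variation at the points $y_i$ and its tangential value at $y_1$ can be prescribed. Nearby zeros of $\mathcal N$ are smooth conformal immersions with $\zeta=0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{flex}]
We solve $D\mathcal N=h$. Write the variation as $\xi=du(V)+\xi^\perp$ and let $\dot\varphi$ be the variation of $\varphi$. By \eqref{hopf}, the tangential part of the equation is $2\db\dot\varphi=\ang{h+\zeta,u_z}$. For a unique $\zeta$ this has a solution $\dot\varphi=q\in W^{1,4}$. Now $\dot\varphi$ is a nonvanishing multiple of $\overline{\db V}$ plus a term of order zero in $\xi^\perp$. Hence, whatever $\xi^\perp$ is, we can find $V$ with $\dot\varphi=q$ and with $V(y_1)$ prescribed.

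Outside $\supp F_0$ the normal part of the equation is $L\xi^\perp=h_1$, where $h_1$ depends only on $h$. It can be solved, with prescribed jets, outside a compact subset of $\Omega$. Otherwise the Fredholm alternative would give a nontrivial solution of $L\xi=0$ on $S^2\setminus\{y_i\}$ vanishing on an open set. We let $F$ be the remaining error. Since $D_v\mathcal N$ is Fredholm, finitely many $F$ suffice, and by density they can be taken as stated.

The last claim follows by integrating \eqref{hopf} against holomorphic vector fields.
\end{proof}

Lemma \ref{flex} allows two arbitrarily small modifications of $u$, which preserve $\gamma_u(y_1)$ and keep the tension supported in $\Omega$. We can make $u$ minimal near $y_1$, because cutting off $F_0$ there is a small change in $L^4$. By Sard's theorem and $n\ge5$, we can also make $u$ an embedding which misses a given point other than $u(y_1)$.

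For a nondegenerate minimal sphere, the same computation shows that $(\xi,\zeta)\mapsto D\T(u)\xi-\zeta$ is onto, with kernel $\{du(V):V\text{ holomorphic}\}$. We fix a right inverse and denote its first component by $D\T^{-1}$. If $F$ is normal, then $\zeta=0$ and $(D\T^{-1}F)^\perp=-L^{-1}F$, where densities are identified with sections through the induced area form.

\section{Two lemmas on necks}\label{necks}

Consider maps $v,v'$ defined on two surfaces, which we call the \emph{parent} and the \emph{child}. Let $z,w$ be coordinates centered at marked points $x,x'$. A \emph{neck} depends on a small scale $\tau$, a radius $\rho\in[\tau^{1/2},1]$, and parameters $c\in\R^n$, $t\in\C$ with $|c|\asymp\tau$ and $|t|\asymp\tau^2$. The domains are joined by $zw=t$. Set
\begin{align*}
\sigma&:=c\log(|z|/\rho)+v'(t/z)-v'(0), & U&:=v+\chi(z/\rho)\sigma, & \beta&:=1-\chi(z/\tau),\\
\sigma'&:=-c\log|w|+v(t/w)-v(0), & U'&:=v'+\chi(w)\sigma', & \beta'&:=\chi(t/\tau w).
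\end{align*}
The maps $U$ and $U'$ agree in the middle of the neck precisely when
\begin{equation}\label{gap} v(0)-v'(0)=c\log(\rho/|t|). \end{equation}
The neck produces on the parent the source
\[ h:=\Gamma(v)(\nabla v,\nabla v)-\beta\,\Gamma(U)(\nabla U,\nabla U)-[\Delta,\chi(\cdot/\rho)]\sigma, \]
and on the child the analogous source $h'$. They are supported in the \emph{neck disks} $\{|z|<\rho\}$ and $\{|w|<1\}$. Finally, let
\[ \Phi_k:=\frac1\pi\int z^k\varphi(U)\,\db\beta,\qquad k=0,1,2. \]
With $a:=v_z(0)$ and $b:=v'_w(0)$, we have $U_z\approx a+\frac c{2z}-\frac{tb}{z^2}$ for $|z|\asymp\tau$. Accordingly, using a dot for the metric at $v(0)$, we define $R_k$ by
\begin{equation}\label{moments}
\Phi_0=a\cdot c+\tau R_0,\qquad \Phi_1=\tfrac14c\cdot c-2t\,a\cdot b+\tau^2R_1,\qquad \Phi_2=-t\,b\cdot c+\tau^3R_2.
\end{equation}

\begin{lemma}[gluing along a tree]\label{glue}
Consider finitely many spheres, called sheets, joined along a tree by necks with disjoint disks. Each sheet carries a map $v\in W^{2,4}$, which is $C^1$-close to a conformal immersion. Assume that \eqref{gap} and $\Phi_0=\Phi_1=\Phi_2=0$ hold at each neck, and that on each sheet
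\[ \T(v)=(\text{sum of the sources of its necks})+F+\zeta,\qquad\zeta\in Z. \]
Here the force $F$ is normal to $U$ (to $v$, outside the neck disks) and vanishes where one of the cutoffs $\beta,\beta'$ of the sheet differs from $1$. Then the maps glue to a weakly conformal map of a sphere, whose tension is given by the forces $F$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{glue}]
Near the marked points the equations say that $\Delta v=-\beta\Gamma(U)(\nabla U,\nabla U)$ and $\Delta v'=-\beta'\Gamma(U')(\nabla U',\nabla U')$. Since $\beta+\beta'=1$ and the equation is conformally invariant, the glued map is harmonic in the middle of the neck. Further out, the commutator in the source cancels the one in $\Delta U$. So the tension is $F+\zeta$.

On a given sheet, multiply \eqref{hopf} by a holomorphic vector field and by the cutoffs $\beta$ or $\beta'$ of all its necks, and integrate by parts. In the coordinate $z$ of any of these necks the field is a quadratic polynomial, so the left-hand side is a combination of the $\Phi_k$. Hence $\zeta=0$. Then $\varphi$ is holomorphic on a sphere, and it vanishes.
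\end{proof}

\begin{lemma}[estimates for one neck]\label{est}
Assume $\|v\|+\|v'\|\le C$.
\begin{itemize}
\item[(i)] Fix $x,x'$ and let $h^0:=-[\Delta,\chi(\cdot/\rho)](c\log(|z|/\rho))$, so that $\int h^0=2\pi c$. Then $h-h^0$, $h'$ and $R_k$ are $O(\tau^{1/2})$. So are their Lipschitz constants with respect to $(v,v',c/\tau,t/\tau^2)$.
\item[(ii)] Let $\rho=1$. Let $u,u'$ be smooth maps such that $\Gamma$ vanishes at $u(p)=u'(p')$, and assume
\[ \|v-u\|+\|v'-u'\|+|x-p|+|x'-p'|\le\tau^{9/10}. \]
Then $R_k=O(\tau)$. Define
\[ H(c):=2\pi c\,\delta_p-D\T(u)\big(c\,\chi(\cdot-p)\log|\cdot-p|\big)\in L^4, \]
and $H'$ similarly. Define $R_k^0$ by \eqref{moments} with $a_0:=u_z(p)$, $b_0:=u'_w(p')$ and the metric at $u(p)$. Then $h-H(c)$, $h'+H'(c)$ and $\tau R^0_k$ are $O(\tau^{4/3})$, with Lipschitz constants $O(\tau^{1/3})$ with respect to $(v,v',x,x',c,t/\tau)$.
\end{itemize}
\end{lemma}

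\begin{proof}[Proof of Lemma \ref{est}]
We treat $h$, the case of $h'$ being the same. With $r:=|z|$ and $S:=U-v$,
\begin{align*} h={}&(1-\beta)\Gamma(v)(\nabla v,\nabla v)-\beta(\Gamma(U)-\Gamma(v))(\nabla v,\nabla v)\\ &-\beta\Gamma(U)(2\nabla v+\nabla S,\nabla S)-[\Delta,\chi(\cdot/\rho)]\sigma. \end{align*}
The term $v'(t/z)-v'(0)$ is $O(\tau^2/r)$, with gradient $O(\tau^2/r^2)$. We will use
\begin{equation}\label{weights} \Big\|\frac\tau{\tau+r}\Big\|_{L^4}\le C\tau^{1/2},\qquad \Big\|\frac\tau r\,(\nabla^2v')(t/z)\Big\|_{L^4(r\ge\tau/2)}\le C, \end{equation}
where the second bound is the change of variables $w=t/z$.

(i) The formula gives $|h-h^0|\le C\tau/(\tau+r)$. Differentiation in the listed variables preserves this bound, except that the derivative in $t/\tau^2$ also produces terms bounded by $C\tau\cdot\frac\tau r|\nabla^2v'|(t/z)$. Both are handled by \eqref{weights}. The $R_k$ are controlled by averages over $\{r\asymp\tau\}$ of $\nabla v(z)-\nabla v(0)$, of $\nabla v'(t/z)-\nabla v'(0)$ and of the oscillation of the metric. Their bounds follow from $W^{2,4}\subset C^{1,1/2}$, since second derivatives have average $O(\tau^{-1/2})$ on this annulus.

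(ii) Now these oscillations are $O(\tau+\tau^{9/10}\tau^{1/2})$, so $R_k=O(\tau)$. The claims on $\tau R^0_k$ follow as in (i). Moreover $|\Gamma(v)|+|\Gamma(U)|\le C(r+\tau^{9/10})$. The terms of $h$ which are not linear in $c\log r$ are therefore bounded by
\[ C(r+\tau^{9/10})\frac{\tau^2}{(\tau+r)^2}+C\tau^2\log^2\tau. \]
In the linear terms, replacing $v$ and $U$ by $u(\cdot-x+p)$ costs $C\tau^{9/10}\tau/(\tau+r)$ pointwise. Removing $\beta$ costs $C\tau^{3/2}|\log\tau|$ in $L^4$. What is left is a translate of $H(c)$. As $|\nabla H(c)|\le C\tau/|\cdot-p|$, it differs from $H(c)$ by $C\tau|x-p|^{1/2}$ in $L^4$. All these errors are $O(\tau^{7/5})$.

Differentiating in $c$ or $t/\tau$ loses a factor $\tau^{-1}$, and the derivatives in $v,v'$ were estimated in (i). The derivatives of $h$ in $x,x'$ are bounded by
\[ C(r+\tau^{9/10})\Big(\frac\tau{(\tau+r)^2}+\beta\frac{\tau^2}{r^2}|\nabla^2v'|(t/z)\Big)+C\frac{\tau}{(\tau+r)^{1/2}}, \]
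which is $O(\tau^{2/5})$ in $L^4$ by \eqref{weights}.
\end{proof}

In the situation of Lemma \ref{glue}, with uniform bounds and $\tau$ small, the glued map is an immersion. Indeed $dU$ is close to $dv$ for $|z|\gg\tau$, and similarly on the child. For $|z|\asymp\tau$, we have $c\cdot U_z=\frac{c\cdot c}{2z}+o(\tau)\ne0$ by \eqref{moments}.

\section{Technical iteration lemmas}\label{core}

\subsection{Informal discussion}
A \emph{tooth} is a tree of spheres waiting to be attached to another surface. Lemma \ref{comb} attaches many teeth to a given immersion, so that their necks replace its tension. It solves all the equations except that each tooth must pass through a certain point with a certain tangent plane. These targets depend very weakly on the teeth.

Lemma \ref{blender} builds exactly minimal teeth whose position and tangent plane can be corrected at all small scales, by adding or removing remote leaves. In Lemma \ref{closing} we iterate these corrections, halving the mismatch each time, and remove the last error by changing the metric. The number of teeth is fixed before the iteration starts, which is why this change is small in $C^\infty$.

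\subsection{Rigorous statements and proofs}
Let $D:=\{|w|<3\}$. We use the maximum norm on $\R^{3n-4}$.

\begin{definition}
A \emph{tooth} $\Theta$ assigns to each small $h\in L^4$, supported in the unit disk, a configuration satisfying the hypotheses of Lemma \ref{glue}, with one exception: $h$ is added to the equation of one sheet, the \emph{root}, in a coordinate disk $D$. This disk meets no neck disk and no support of $Z$, and the force vanishes on $\{|w|\le1\}$. We call $\Theta(h)\in W^{2,4}(D)$ the restriction of the map of the root.

A \emph{system} is a set of teeth, defined on a common ball and uniformly Lipschitz, with values in a small ball around a conformal immersion. It comes with a radius $r>0$ and a chart $j$ of $\Gr$, defined near the tangent plane of this immersion at $0$. We write $j(v')$ for $j(\gamma_{v'}(0))$, and call $\{|j|<r/2\}$ the \emph{range} of the system. A \emph{deformation} of $\Theta$ is a continuous family $\Theta^\theta$ in the system such that
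\begin{equation}\label{deform} \|\Theta^\theta(h)-\Theta(h)\|\le C|\theta|,\qquad |j(\Theta^\theta(h))-j(\Theta(h))-\theta|\le\tfrac14|\theta|. \end{equation}
\end{definition}

\begin{lemma}[attaching many teeth]\label{comb}
Let $u:S^2\to\R^n$ be a smooth conformal embedding whose tension is supported in a nonempty bounded open set $\Omega\subset\C$. Assume that $\gamma_u(\overline\Omega)$ is covered by the ranges of finitely many systems. For $d>0$ small there are points $x_i\in\Omega$, each assigned to a system whose range contains $\gamma_u(x_i)$, with the following property. Every choice of teeth $\Theta_i$ in these systems determines a map $v$, necks at the $x_i$ with sources $h_i'$ on the teeth, and vectors $E_i\in\R^{3n-4}$ such that, uniformly as $d\to0$:
\begin{itemize}
\item[(a)] $v\to u$ in $C^1$, $\|v\|\le C$, and $E_i=j(\Theta_i(0))-j(\gamma_u(x_i))+o(1)$;
\item[(b)] for another choice $\tilde\Theta_i$,
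\[ \big|\tilde E_i-E_i-j(\tilde\Theta_i(h_i'))+j(\Theta_i(h_i'))\big|\le o(1)\max_l\|\tilde\Theta_l(h_l')-\Theta_l(h_l')\|; \]
\item[(c)] if all the $E_i$ vanish, Lemma \ref{glue} applies, with no force on the sheet of $v$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{comb}]
Take $F_0,\mathcal F,\mathcal N$ from Lemma \ref{flex} and a right inverse $\mathcal R$ of $D\mathcal N$. Fix a nonempty compact subset of $\Omega$ containing the supports of $F_0$ and $\mathcal F$, and consider the squares of a grid of side $4d$ which meet it. In each square place two disjoint disks of radius $d$, and let the $x_i$ be their centers. Choose also a vector $\nu$, normal to $u$ at the center of the square, of length $2\max|F_0|+1$. Set $\tau:=d^2$, $\rho:=d$ and
\[ n_i:=P_v(x_i)\big((F_0+F)(x_i)\pm\nu\big),\quad c_i:=\frac{4\tau}\pi\big(n_i+dv(x_i)\alpha_i\big),\quad t_i:=\frac{c_i\cdot c_i}{8a_i\cdot b_i}+\tau^2\hat t_i, \]
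with opposite signs at the two points of a square. After reversing the orientation of a tooth if necessary, $|a_i\cdot b_i|$ is bounded below.

The unknowns are $(\xi,F,\zeta)$, where $\xi=v-u$, the small numbers $\alpha_i,\hat t_i\in\C$, and the maps $v_i'$. Since $a_i\cdot n_i=0$, the equations $\Phi_0=\Phi_1=0$ express $\alpha_i$ and $\hat t_i$ as bounded linear functions of $R_0$ and $R_1$. The teeth impose $v_i'=\Theta_i(h_i')$. The equation for $v$ is
\[ \mathcal N(v,F,\zeta)=\sum_ih_i-P_v(F_0+F)=\mathcal K+O(\tau^{1/4})+O(\max|\alpha_i|), \]
where $\mathcal K:=\sum_ih_i^0|_{\alpha_i=0}-P_v(F_0+F)$. We have summed Lemma \ref{est}(i) in $L^4$ over $O(\tau^{-1})$ disjoint disks; the Lipschitz bounds add up in the same way.

The term $\mathcal K$ is bounded and Lipschitz from $C^1\times\mathcal F$ to $L^\infty$. Because $\int h^0_i=2\pi c_i$, its mean over each square is $O(d^{1/2})$, with Lipschitz constant $O(d^{1/2})$ on $W^{2,4}\times\mathcal F$. So $\mathcal K$ and its difference quotients tend weakly to zero. As $\mathcal R$ is compact into $C^1\times\mathcal F\times Z$, the size and Lipschitz constant of $\mathcal R\mathcal K$, with values in this space, are at most some $\omega(d)\to0$. Finally, $\mathcal N-D\mathcal N$ is quadratic in $\|\xi\|_{C^1}+|F|$.

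Put $\delta:=(\omega+\tau^{1/4})^{1/3}$ and use the norm
\[ \big(\|\xi\|_{C^1}+\delta\|\xi\|+|F|+|\zeta|\big)+\delta^{-1}\max(|\alpha_i|+|\hat t_i|)+\max\|v_i'\|. \]
Restrict the first two terms to be at most $C\delta$, and the $v_i'$ to the balls of their systems. After applying $\mathcal R$, the equations define a self-map of this set with Lipschitz constant $O(\delta)$. We take its fixed point. If the teeth are changed and $\kappa$ denotes the maximum in (b), then $v_i'$ changes by $\tilde\Theta_i(h_i')-\Theta_i(h_i')+O(\delta\kappa)$. The other unknowns change by $O(\delta\kappa)$ in the above norm.

It remains to impose \eqref{gap} and $\Phi_2=0$. The latter has the form $n_i\cdot dv_i'(0)=\varrho_i$, where the linear form $\varrho_i$ is a combination of $R_2$ and $\alpha_i$. Let $\Pi_i$ be the projection onto the tangent plane of $v$ at $x_i$. Define $Q_i\in\Gr$ as the image of
\[ \Pi_i\,dv_i'(0)+|n_i|^{-2}n_i\varrho_i, \]
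based at $v(x_i)-c_i\log(d/|t_i|)$. If $\gamma_{v_i'}(0)=Q_i$, this linear map equals $dv_i'(0)$, since the two have the same image and the same projection. Both conditions then hold. We set $E_i:=j(v_i')-j(Q_i)$. Since $Q_i=\gamma_u(x_i)+o(1)$, and $Q_i$ changes by $o(1)\kappa$ with the teeth, (a) and (b) follow.
\end{proof}

We record a consequence of (b) and Brouwer's theorem, applied to $\theta\mapsto\theta-E(\theta)$:
\begin{equation}\label{brouwer}
\parbox{0.85\textwidth}{if $\max|E_i|\le e$ and the teeth have deformations defined for $|\theta|\le2e$, then all the $E_i$ vanish for some choice of $\Theta_i^{\theta_i}$.}
\end{equation}
Here \eqref{deform} is needed only at $h=h_i'$.

\begin{lemma}[minimal teeth adjustable at all scales]\label{blender}
Let $g,X_0,X_1,Y$ be as in Theorem \ref{three}. Every $C^\infty$-neighborhood of $g$ contains a nonempty open set $\mathcal U$ of metrics, each having a system with the following properties. For every $K$ it contains sets $\mathfrak T_0,\dots,\mathfrak T_K$ of teeth without forces, such that:
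\begin{itemize}
\item[(a)] some $\Theta\in\mathfrak T_0$ has $|j(\Theta(0))|\le r/4$;
\item[(b)] given $k<K$, $\Theta\in\mathfrak T_k$, $h$ and $|\theta|\le2^{-k}r$, there is $\tilde\Theta\in\mathfrak T_{k+1}$ with
\[ \|\tilde\Theta(h)-\Theta(h)\|\le C2^{-k}r,\qquad|j(\tilde\Theta(h))-j(\Theta(h))-\theta|\le\tfrac142^{-k}r; \]
\item[(c)] all these teeth have deformations, for $|\theta|\le r$, with forces of size $O(|\theta|)$ supported in $\{1<|w|<2\}$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{blender}]
\emph{Step 1: preparation.} Label the crossings of $X_0$ and $X_1$ by $1,2,3,4$, and those of $Y$ and $X_1$ by $y_1,\dots,y_m$, where $m:=3n-6$. At each of them choose a preimage on both spheres. Choose a disk $D$ of $Y$ whose closure consists of free points, and call $y_0$ its center.

By Lemma \ref{perturb}, after a small change of $g$ the spheres are nondegenerate and, at each crossing $p$, their tangent planes meet only at $0$ and satisfy $a_0\cdot b_0\ne0$. Let $N_p$ be the common normal space, which has dimension $n-4\ge1$. For distinct crossings $p,q$ on a sphere $X$, let $G^X_{pq}:N_q\to N_p$ be $\G^X(p,q)$ followed by the projection. By Lemma \ref{perturb}(iii) these maps can be made generic, and in particular invertible. Set
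\[ A_q:=G^{X_0}_{1q}G^{X_1}_{q1}\in GL(N_1),\qquad q=2,3, \]
and let $A_\omega$ be the product associated with a word $\omega$ in the letters $2,3$.

Generically, some $A_\omega$ has a simple real eigenvalue of strictly largest modulus. Indeed, if $A_2$ does not, we may assume that it has a dominant invariant plane, on which it is a multiple of an irrational rotation. We may also assume that the compression of $A_3$ to this plane has nonzero conformal and anticonformal parts. Composed with a suitable rotation, this compression is symmetric with eigenvalues of distinct moduli. So $A_2^kA_3$ works for some large $k$.

Let $\Pi$ be the dominant spectral projection of $A_\omega$, and let $f_*$ span its image. Choose a letter $q$ of which $\omega$ is not a power. By the Cayley--Hamilton theorem, $\Pi A_q^l\Pi\neq0$ for some $l\ge1$. The two words
\[ (\omega^kq^l\omega^{k+1})^2,\qquad(\omega^{k+1}q^l\omega^k)^2, \]
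which we call \emph{blocks}, are distinct and have the same length. As $k\to\infty$, both have matrix $\mu_k(\Pi+o(1))$ with $\mu_k>0$.

Using Lemma \ref{perturb}(iii) on $Y$ alone, we arrange that the $1$-jets at $y_0$ of
\begin{equation}\label{fields} -\G^Y(\cdot,y_i)\,G^{X_1}_{y_i1}f_*,\qquad i=1,\dots,m, \end{equation}
form a basis of the space of normal $1$-jets. We then choose the chart $\R^n$ so that $\Gamma$ vanishes at all the crossings.

\emph{Step 2: the trees.} The root is $Y$. At each $y_i$ we attach a copy of $X_1$, and to it, at the crossing $1$, a copy of $X_0$. Starting from such a copy, the letter $q$ means: attach a copy of $X_1$ at $q$, and to it a copy of $X_0$ at $1$. We follow all concatenations of blocks up to some finite length. At the end of each concatenation of $\nu\ge1$ blocks we may or may not attach a leaf $X_1$ at the crossing $4$. This gives $2^\nu$ \emph{switches} of type $(i,\nu)$.

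Pick nonzero vectors $e_p\in N_p$, with $G^{X_0}_{14}e_4=f_*$. Under the metric $e^{2\ep\psi}g$ each sphere $X$ moves by $\ep\kappa_X+O(\ep^2)$. By Lemma \ref{perturb}(ii), we can choose $\psi$, supported away from $D$ and the neck disks, so that $\kappa_{\rm parent}-\kappa_{\rm child}$ has $N_p$-component $e_p$ at each crossing. Define $\tau$ and $\ell$ by
\[ \ell=2\log(1/\tau),\qquad\tau\ell=\ep. \]
We solve the equations of Lemma \ref{glue} for this metric, with $\rho=1$. The main unknowns are the $N_p$-components $f_e$ of the vectors $c_e$, where $e$ is an edge at the crossing $p$. We take $|f_e-\tau e_p|\le\frac12\tau|e_p|$. The auxiliary unknowns are the displacements $\xi$ of the sheets and of the marked points, of size $O(\ep)$, together with
\[ c_e-f_e,\qquad\tau^{-1}\Big(t_e-\frac{f_e\cdot f_e}{8a_0\cdot b_0}\Big), \]
of size at most $\tau^{5/4}$.

Let $R$ denote any term of size $o(\tau^{5/4})$ and Lipschitz constant $O(\tau^{1/4})$. In the equations of a sheet, or of an edge incident to it, such terms will involve only the necks of the incident sheets and the sheets at their other ends. By Lemma \ref{est}(ii), the conditions $\Phi_k=0$ say that the last two unknowns equal $R$. On each sheet we solve
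\begin{equation}\label{sheet} \xi=\ep\kappa+\sum_e\pm D\T^{-1}H(f_e)+R. \end{equation}
Outside its neck disk, $D\T^{-1}H(f)$ has normal part $-\G(\cdot,p)f$. We substitute these equations in \eqref{gap}. Its components along the two tangent planes give the marked points as affine functions of the $f_e$, up to $R$. Its component in $N_p$ reads
\begin{equation}\label{edge} \ell f_e=\ell\tau e_p+\sum_{e'}\pm G_{ee'}f_{e'}+b_e(f_e)+R. \end{equation}
Here $e'$ runs over the edges adjacent to $e$, with a plus sign for those attached to the child of $e$. The function $b_e$ is $O(\tau)$ and has bounded Lipschitz constant.

Use the supremum norm, with weight $1$ on the $f_e$ and $\ell^{-2}$ on the auxiliary unknowns. The system is then a contraction with constant $O(1/\ell)$, uniformly in the tree. Having fixed $\ep$, this persists for all metrics in a small neighborhood $\mathcal U$ of $e^{2\ep\psi}g$, whose effect is absorbed in $R$.

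On the root we add $D\T^{-1}h+du(V)$ to \eqref{sheet}. Here $u$ parametrizes $Y$, the field $V$ is constant in the coordinate $w$, and $\|h\|+|V|\le\tau^2$. This defines the teeth. Their response to a change of $(h,V)$ is the linear one, up to an error $O(1/\ell)$ times its size.

\emph{Step 3: the effect of a switch.} Compare two solutions which differ by one switch. Let $e_1,\dots,e_s$ be the path of edges from the root to the optional leaf. Let $\delta f_k$ be the change of $f_{e_k}$, with $\delta f_s:=\pm f_{e_s}$. For $k<s$, let $m_k$ be the weighted norm of the difference on the component of the root in the tree deprived of $e_{k+1}$, and put $m_s:=\tau$. The equations give
\begin{align*} m_k&\le C\ell^{-1}(m_k+|\delta f_{k+1}|)+\tau^{1/5}m_{k+1},\\ |\ell\,\delta f_k-G_{e_ke_{k+1}}\delta f_{k+1}|&\le Cm_k+\tau^{1/5}m_{k+1}. \end{align*}
Since the $G$'s are invertible, downward induction yields $m_k\le C\ell^{-1}|\delta f_{k+1}|$ for $k\ge0$, and $m_k\le C|\delta f_k|$ for $k\geq 1$. Hence
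\[ \delta f_k=\ell^{-1}\big(G_{e_ke_{k+1}}+O(1/\ell)\big)\delta f_{k+1}. \]
By \eqref{sheet}, the root changes by $D\T^{-1}H(\delta f_1)+O(|\delta f_1|/\ell)$.

Fix a small $\eta>0$. Take the blocks long, and then $\ep$ small. Passing through a block preserves the cone $\{|f-\Pi f|\le\eta|\Pi f|\}$ and multiplies $\Pi f$ by a factor in $[0.9\mu,1.1\mu]$, for a fixed $0<\mu<\frac12$. So turning a switch of type $(i,\nu)$ on or off changes $\Theta(h)$ by
\[ \pm\lambda(\xi_i+O(\eta)),\qquad \tfrac12\lambda_0(0.9\mu)^\nu\le\lambda\le2\lambda_0(1.1\mu)^\nu. \]
Here $\lambda_0>0$ is fixed, and $\xi_i$ is a field independent of $\eta$ and $\ep$ whose normal part on $D$ is \eqref{fields}. Choose the chart $j$ so that its differential sends $\xi_1,\dots,\xi_m,\partial_1u,\partial_2u$ to the standard basis of $\R^{3n-4}$.

\emph{Step 4: conclusion.} We start with $V=0$ and with half of the switches of each type turned on. At step $k$ we obtain the last two components of $\theta$ by changing $V$. We obtain the $i$-th one by flipping switches of type $(i,\nu)$, where $\nu$ is minimal such that $2\lambda_0(1.1\mu)^\nu\le\eta2^{-k}r$. Each of them has $\lambda\ge c(9/11)^\nu2^{-k}r$, so at most $C(11/9)^\nu$ are needed, and the total error is $O(\eta2^{-k}r)$.

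A given $\nu$ is used in a bounded number of steps. If $r$ is small, all the $\nu$ that occur are so large that fewer than $2^{\nu-1}$ switches of each type are ever flipped. Thus (b) holds, with $\mathfrak T_k$ the set of teeth reached in $k$ steps in a sufficiently deep tree. To get (a), center $j$ at an accumulation point of the initial tangent planes, as the depth tends to infinity.

By unique continuation there are smooth normal densities $F_\theta$, supported in $\{1<|w|<2\}$, and fields $V_\theta$, both linear in $\theta$, such that $dj(D\T^{-1}F_\theta+du(V_\theta))=\theta$. Adding $V_\theta$ and the force $P_vF_\theta$ proves (c).
\end{proof}

For small $\theta$, the last paragraph applies equally to any normal force in the same annulus which is within $\eta|\theta|$ of $F_\theta$ in $L^4$ and has Lipschitz constant $O(|\theta|)$ in $v$. From now on $U_0\subset\Gr$ denotes the range of the system of Lemma \ref{blender}.

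\begin{lemma}[closing up]\label{closing}
Let $g\in\mathcal U$, and let $u,\Omega$ be as in Lemma \ref{comb}, with $\gamma_u(\overline\Omega)\subset U_0$. There are metrics converging smoothly to $g$ with nondegenerate minimal embeddings of $S^2$ which converge to $u$ in $C^\infty_{loc}(S^2\setminus\overline\Omega)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{closing}]
Fix $d$ small in Lemma \ref{comb}, and let $\tau=d^2$. The initial teeth give $\max|E_i|\le r$. If $\max|E_i|\le2^{-k}r$, we apply Lemma \ref{blender}(b) with $h=h_i'$ and $\theta=-E_i$. By Lemma \ref{comb}(b) the new errors are at most $2^{-k-1}r$. After $K$ steps, \eqref{brouwer} gives a conformal immersion whose tension is $O(2^{-K})$ and is supported in the annuli $A_i:=\{1<|w|<2\}$ of the roots.

Let $K\to\infty$. Along a subsequence, the sheet of $v$, its necks and the disks $D$ converge in $C^1$ to a compact immersed minimal surface $S$ with boundary. If $Y$ is a double cover, we include in $S$ the limits of the disks antipodal to $D$. Since $\overline D$ was free, $\partial S$ and the remaining parts of the trees stay away from the images of the disks $\{|w|\le2\}$.

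We claim that almost every point of $A_i$ is covered only once by $S$. Otherwise an open subset of $A_i$ coincides with another piece of $S$. By unique continuation the coincidence propagates along a path to the $i$-th neck and around its waist $\{|z|=\tau\}$. At scale $\tau$ this neck is $C^1$-close to a catenoid, because the two tangent planes nearly agree. Along the waist, which has length $O(\tau)$, the tangent plane turns by a definite angle. On $S$ this happens only in the regions $\{|z|\asymp\tau\}$ of the necks. As $u$ is an embedding, different necks are at distance at least $cd\gg\tau$ in $M$. So the second piece lies in the same neck, which is impossible since the catenoid is embedded.

The singly covered points thus form an open subset of $A_i$ of full measure. We can therefore find smooth functions $\psi_{i,\theta}$ on $M$, linear in $\theta$, whose supports meet only this sheet and for which $|\nabla v_i'|^2P_{v_i'}\nabla\psi_{i,\theta}$ is within $\frac\eta2|\theta|$ of $F_\theta$ in $L^4$. They do not depend on $K$. For $K$ large we apply \eqref{brouwer} again, with these forces. We get $\theta_i=O(2^{-K})$ and a conformal immersion which is harmonic for $\exp(2\sum_i\psi_{i,\theta_i})g$.

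This immersion is somewhere injective, so Lemma \ref{perturb} makes it nondegenerate and embedded. Letting $K\to\infty$ and then $d\to0$, we conclude by elliptic regularity.
\end{proof}

\section{The Runge property}\label{runge}

Fix $g\in\mathcal U$, which we may assume to have positive sectional curvature.

\begin{definition}
Given an open set $U\subset\Gr$, a smooth immersion $u$ is \emph{$U$-supported} if $\gamma_u^{-1}(U)$ is nonempty and contains the support of its mean curvature. We let $U_{k+1}$ be the set of all tangent planes of $U_k$-supported spheres.
\end{definition}

By Lemma \ref{flex} these sets are open. A $U_{k-1}$-supported sphere is $U_k$-supported, so $U_1\subseteq U_2\subseteq\cdots$. By Lemma \ref{blender}(a), there is a $U_0$-supported minimal sphere $X_*$.

\begin{lemma}[all planes are reached]\label{all}
We have $U_k=\Gr$ for some $k$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{all}]
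Let $U:=\bigcup_{k\ge1}U_k$. By compactness it suffices to show that $U=\Gr$, and every $U$-supported sphere has all its planes in $U$. We use a standard local fact. In normal coordinates at $x$, a Euclidean minimal disk or annulus of size $\lambda\to0$ and controlled shape can be corrected to a $g$-minimal one with the same tangent plane at $x$. After rescaling to unit size, the correction is $O(\lambda^2)$ in $C^2$. This follows from the implicit function theorem, as the Jacobi equation on a bordered surface can be solved with a prescribed $1$-jet.

First, $U$ is a union of fibers. Let $P\in U$ be a plane at $x$ and let $P'\ne P$ share a line with it. Some catenoid with ends parallel to $P$ is tangent to $P'$ at the origin. Take a large compact piece of it, shrink it and correct it. Attach its ends, by graphs of small slope, to two copies of a $U$-supported sphere tangent to $P$, each with a small disk removed. The result is a $U$-supported sphere, so $P'\in U$. Any two planes at $x$ are connected by two such moves. Hence $U$ consists of all the planes over an open set $W\supset X_*$.

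Next, a minimal disk with boundary in $W$ is contained in $W$. Indeed, two copies of it can be joined by a thin rim inside $W$ to form a $U$-supported sphere.

Suppose that $W\ne M$, and let $x\notin W$ minimize the distance from $X_*$. Let $\gamma$ be a shortest geodesic from $X_*$ to $x$, of length $d_0$. Transport an orthonormal basis $e_1,e_2$ of $TX_*$ along it, and let $P$ be their span at $x$. Varying $\gamma$ by these parallel fields, and by fields vanishing at $X_*$ in the other directions, we get a smooth function $\phi\ge\dist(\cdot,X_*)$ near $x$. It satisfies $\phi(x)=d_0$, $\nabla\phi(x)=\dot\gamma$ and, since $X_*$ is minimal,
\[ \operatorname{tr}_P\nabla^2\phi=-\int_\gamma\big(\sec(e_1,\dot\gamma)+\sec(e_2,\dot\gamma)\big)<0. \]
Take a small minimal disk tangent to $P$ whose second fundamental form, in the direction $\dot\gamma$, almost cancels the trace-free part of $\nabla^2\phi|_P$. On it $\phi$ has a strict maximum at $x$. Its boundary then lies in $W$, so $x\in W$, a contradiction.
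\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Let $g\in\mathcal U$, let $B\subsetneq\Sigma$ be a compact smooth subsurface, and let $u$ be a minimal immersion of a neighborhood of $B$. We claim that $u|_B$ is a smooth limit of nondegenerate minimal embeddings of $\Sigma$, for metrics converging smoothly to $g$.

\emph{Genus zero.} Since $M$ is simply connected and $n\ge5$, after shrinking the neighborhood $u$ extends to an immersion of $\Sigma$. We give $\Sigma$ the induced conformal structure. By Lemma \ref{all}, for some $k$ the mean curvature is supported in a nonempty open set $\Omega$ with $\overline\Omega\subset\gamma_u^{-1}(U_k)\setminus B$. By the remarks after Lemma \ref{flex}, we may assume that $u$ is an embedding into $\R^n$.

If $k\ge1$, each plane of $\gamma_u(\overline\Omega)$ is tangent to a $U_{k-1}$-supported sphere. We may take this sphere in $\R^n$ and minimal near the point of tangency. Solving $\mathcal N=h$ by Lemma \ref{flex} gives a tooth with one sheet and a deformation of it, defined for $|\theta|\le2r$ with $r$ small. Its forces are supported where its planes belong to $U_{k-1}$. The ranges of finitely many such systems cover $\gamma_u(\overline\Omega)$. Lemma \ref{comb} and \eqref{brouwer} produce an immersion of $\Sigma$, arbitrarily close to $u$ near $B$, which satisfies the same assumptions with $k-1$ in place of $k$. After $k$ steps, Lemma \ref{closing} proves the claim.

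\emph{Positive genus.} The teeth are unchanged, and only the sheet containing $B$ needs attention. Let $Z$ be dual to its holomorphic vector fields, and use flat coordinates on a torus. Fix a space $\mathcal B$ of smooth Beltrami differentials, supported in a disk $B_0$ inside $B$ and dual to the holomorphic quadratic differentials. We let the conformal structure vary with $\mu\in\mathcal B$, and add the equation that the energy be critical in $\mu$, namely that $\varphi$ annihilate these variations. There are three modifications.

In Lemma \ref{flex}, $q$ is determined by $\db q$ and by its pairing with $\mathcal B$, and $\dot\varphi=q$ is solved for $(V,\mu)$. The claim on the tangential value is not needed for this sheet.

In Lemma \ref{comb}, we take disjoint squares in finitely many charts. They leave out an area $O(d)$, so $\mathcal K$ still tends weakly to zero. To control the terms $\mu\nabla^2\xi$, we add the $W^{2,4}(B_0)$-norm to the $C^1$-norm. On sources supported in $\Omega$, the operator $\mathcal R$ is still compact for this norm.

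In Lemma \ref{glue}, we again get $\zeta=0$, so $\varphi$ is holomorphic and annihilates the variations in $\mathcal B$. Each disk $\{|z|<d\}$ has been replaced by a disk containing the annulus $\{|t|<|z|<d\}$, whose modulus tends to infinity. By Koebe's distortion theorem, the glued surface is $(1+o(1))$-quasiconformal to the original one through a map which is the identity on $B$. So $\mathcal B$ still separates its holomorphic quadratic differentials, and $\varphi=0$.

\emph{Baire's argument.} Given an open set $\mathcal O\subset C^\infty(B,M)$, let $\mathcal A\subset\mathcal U$ be the set of metrics for which some minimal immersion of a neighborhood of $B$ restricts to an element of $\mathcal O$. Let $\mathcal A'$ be the set of those for which a nondegenerate minimal embedding of $\Sigma$ does. The set $\mathcal A'$ is open, and by the claim its closure contains $\mathcal A$. Hence $\mathcal A'\cup(\mathcal U\setminus\overline{\mathcal A})$ is open and dense in $\mathcal U$. Intersect these sets over all genera, a countable family of $B$'s exhausting every proper open set, and countable bases of $\mathcal O$'s. The resulting metrics have the Runge property.
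\end{proof}

\section{Intersecting spheres from an unstable one}\label{crossing}

Let $u$ be an unstable prime minimal sphere. By Lemma \ref{perturb} we may assume that it is nondegenerate and has embedded image. We will push a copy of it in an unstable direction and hold it back by $N$ necks, each leading to a separate copy. Three such spheres, of different heights, will be made to intersect.

Lemma \ref{coulomb} gives points $x_i$, unit normal vectors $e_i$ and a number $\ell$, with $cN\le\ell\le CN\log N$, such that the sections
\[ s:=-\sum_k\G(\cdot,x_k)e_k,\qquad s_i:=s+\G(\cdot,x_i)e_i \]
satisfy, for $N$ large,
\begin{equation}\label{balance} s_i(x_i)=\ell e_i+O(\log N),\qquad\ang{\nabla s_i(x_i),e_i}=O(1),\qquad\dist(x_i,x_k)\ge N^{-0.51}. \end{equation}
If $u$ is a double cover, $L$ has a negative eigensection which is even or odd. In this case we apply the lemma on $\R P^2$ to sections of that parity, and lift the configuration.

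Set $d:=N^{-3/5}$. The separation of the points gives $|\nabla s_i|\le CN^{1.01}$ on $B_{4d}(x_i)$, and $|\nabla s|\le CN^{1.01}$ outside the disks $B_{d/4}(x_i)$. Let $\tau$ be one of the numbers $e^{-\ell/2}$, $\frac14e^{-\ell/2}$, $\frac1{16}e^{-\ell/2}$, which are smaller than any power of $1/N$. Below, \emph{height} refers to normal graphs over $u$, and $r:=\dist(\cdot,x_i)$.

\begin{lemma}[a minimal cap]\label{cap}
Let $\eta$ be a bounded normal vector at $x_i$. For $N$ large there are an immersed minimal disk and a vector $f$, with $\ell f=\tau(s_i(x_i)+\eta)+O(\tau)$, such that the part of the disk over $\{r\ge\tau^{1/2}\}$ consists of two graphs:
\begin{itemize}
\item a leaf, over all of $\{r\ge\tau^{1/2}\}$, of height $f\log(1/r)+O(\tau)$;
\item a collar, ending at $r=2d$, of height $f(\ell-\log(1/r))+O(\tau)$ for $r\le N^{-2}$ and $\tau(s+\eta+O(N^{-1/2}))$ for $r\ge d/4$.
\end{itemize}
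Moreover, given a point with $r=e^{-\ell/5}$ and a height $\frac45\tau s_i(x_i)+O(\tau)$, we can choose a bounded $\eta$ so that the collar has exactly this height at this point.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{cap}]
Take a chart in which $\Gamma(u(x_i))=0$. We join two copies of $u$, with opposite orientations, by a neck with $\rho=1$ and $x=x_i$. Let $J$ be a local Jacobi field with $J(x_i)=\eta$ and $\nabla J(x_i)=\theta\otimes e_i$, depending linearly on $(\eta,\theta)$. Let $\tilde s$ be $s_i+J$, cut off between the radii $3d$ and $4d$. On the parent we put the force $-\tau P_UL\tilde s$.

Let $f$ be the normal part of $c$, and assume
\begin{equation}\label{box} |f/\tau-e_i|\le N^{-0.99},\qquad|\theta|\le N^{0.03}. \end{equation}
As in Step 2 of Lemma \ref{blender}, we use Lemma \ref{est}(ii) to solve by contraction the equations of the two sheets, the tangential part of \eqref{gap} for $x'$, and $\Phi_1=\Phi_2=0$ for $t$ and $c-f$. The solution is continuous in $(f,\theta,\eta)$. The maps $v$ and $v'$ are graphs of $\tau\tilde s+O(\tau)$ and $O(\tau)$ in $C^1$, and the marked points lie over points at mutual distance $O(\tau^{5/4})$.

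Two equations remain. The normal part of \eqref{gap} is
\[ \ell f=\tau(s_i(x_i)+\eta)+O(\tau). \]
Since $\Phi_2=0$ and $R_0,R_2=O(\tau)$, the equation $\Phi_0=0$ compares the slopes of the two graphs in the direction of $f$, and takes the form
\[ \ang{f/\tau,\nabla s_i(x_i)+\theta\otimes e_i}=O(1). \]
By \eqref{balance} and \eqref{box}, these can be written as $f/\tau=e_i+O(N^{-1}\log N)$ and $\theta=O(N^{0.02})$, with continuous right-hand sides. Brouwer's theorem gives a solution.

We apply Lemma \ref{glue} and discard the part of the parent beyond $r=2d$, which contains the force. The heights of the leaf, and of the collar for $r\le N^{-2}$, are read off from the definitions of $U$ and $U'$. For $r\ge d/4$ the collar has height $\tau(s_i+J)-\G(\cdot,x_i)f+O(\tau^{5/4})$, which gives the stated estimate by \eqref{box}.

At $r=e^{-\ell/5}\asymp\tau^{2/5}$ the collar has height $\frac45\tau(s_i(x_i)+\eta)+O(\tau)$. Given a bound on $\eta$, the constant here is independent of it once $N$ is large. So the last requirement is an equation $\eta=O(1)$, which we include in the application of Brouwer's theorem.
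\end{proof}

\begin{proof}[Proof of Theorem \ref{seed}]
Select $3n-2$ of the points $x_i$ at mutual distance at least $3N^{-1/10}$ in the image. This is possible because a ball of this radius contains $O(N^{0.82})$ of them. We construct $X_0,X_1,Y$ in this order, with the three decreasing values of $\tau$.

At $r=e^{-\ell/5}$, a leaf built with the value $4\tau$ has height $\frac45\tau s_i(x_i)+O(\tau)$. By the last part of Lemma \ref{cap}, we can make the collars of $X_1$ meet the leaves of $X_0$ at four selected necks. Likewise, we make the collars of $Y$ meet the leaves of $X_1$ at the other selected necks. For each sphere, extend the resulting vectors $\eta$ by bump functions of radius $N^{-1/10}$ to a section $\bar\eta$; for $X_0$ take $\bar\eta=0$. At all the remaining necks use the cap with $\eta=\bar\eta(x_i)$.

Let $\hat s$ be $s+\bar\eta$, cut off inside the disks $B_{d/4}(x_i)$. By nondegeneracy there is a graph of height $\tau\hat s+O(\tau^{3/2})$, in every $C^k$, whose mean curvature is the normal projection of $-\tau L\hat s$. We interpolate between this graph and the collars on the annuli $\{d/2<r<d\}$. There the heights differ by $O(\tau N^{-1/2})$, and interior estimates give the corresponding bounds on derivatives at scale $d$. We obtain an immersed sphere whose mean curvature $\mathbf H$ satisfies
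\[ |\mathbf H|\le C\tau(N^{-1/2}d^{-2}+N^{1/5})\le C\tau N^{7/10},\qquad|\nabla\mathbf H|+|\nabla^2\mathbf H|\le\tau N^C. \]
It is supported on the central graph, over
\[ \Big(\supp\bar\eta\cup\bigcup_iB_d(x_i)\Big)\setminus\bigcup_iB_{d/2}(x_i). \]
On this set $|s|\ge\ell/2$, by the gradient bounds. Over it the three central graphs have heights $\tau(s+O(1))$, while all the leaves have height $O(\tau\log N)$. Hence the neighborhood of radius $c\tau N$ of $\supp\mathbf H$ meets no other sheet. For a double cover of odd parity this is still true, as the two halves have opposite heights. For even parity we make all choices invariant under the antipodal map, and the statement holds for the quotient.

Let $y$ be the normal displacement from a central graph, and set
\[ \psi:=\tfrac12\ang{\mathbf H,y}\,\chi\big(|y|/(c\tau N)\big), \]
summed over the three spheres. All three are minimal for $e^{2\psi}g$, and $\|\psi\|_{C^2}\le CN^{-3/10}$. They are prime and have distinct images because of the separation just noted.
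\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For the round metric, apply Theorem \ref{three} to three great spheres through a common circle.

In general we use Moore's theorem \cite{Mo} (see also \cite{Wh}): for a $C^\infty$-generic metric in dimension at least four, somewhere injective closed branched minimal surfaces, orientable or not, have no branch points. We perturb $g$ to such a metric. By \cite{SU} there is a nonconstant harmonic sphere. It factors through a somewhere injective sphere or projective plane \cite{GOR}, so we get a prime minimal sphere. By \cite{MM}, strict quarter-pinching implies positive isotropic curvature, and then every nonconstant harmonic sphere has index at least $\frac{n-3}2$ for the energy. The index for the area is no smaller \cite{EM}, so our sphere is unstable. Since positivity of the curvature is a $C^2$-open condition, Theorems \ref{seed} and \ref{three} conclude the proof.
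\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
Fix $\Sigma$ and a nonempty open set $O\subset\Gr$. Every plane is tangent to a small minimal disk. So, by Theorem \ref{main} and Lemma \ref{perturb}(i), a $C^2$-dense set of quarter-pinched metrics has a nondegenerate minimal embedding of $\Sigma$ with a tangent plane in $O$. Such an embedding persists under $C^2$-small changes of the metric, by the implicit function theorem in $W^{2,4}$. We intersect the resulting open dense sets over all genera and a countable basis of $\Gr$.
\end{proof}

\appendix
\section{Two auxiliary lemmas}

\begin{lemma}[perturbations of the metric]\label{perturb}
Consider finitely many closed minimal immersions with distinct images, each somewhere injective or a prime sphere. Mark finitely many points on them, no two being antipodal on a double cover.
\begin{itemize}
\item[(i)] A $C^\infty$-small change of the metric keeps them minimal and makes them nondegenerate.
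\item[(ii)] Assume that they are nondegenerate, and choose a free point on each. The normal $1$-jets of the perturbed surfaces at the marked points depend submersively on conformal factors supported near these free points. In particular, the images can be made embedded.
\item[(iii)] Assume that they are nondegenerate spheres. By small changes of the metric which keep them minimal, one can perturb independently the matrices $\G(p,q)$, for unordered pairs of distinct marked points on the same sphere. For one marked point $y_0$, one can include the first derivatives of $\G(\cdot,q)$ at $y_0$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{perturb}]
Near a free point take Fermi coordinates $(x,y)$. Adding $V(y,y)\,g_{kl}dx^kdx^l+2\ang{A_ky,dy}\,dx^k$ to the metric keeps the surface minimal. Up to constant factors, it adds
\begin{equation}\label{variation} \int V(\xi,\xi)+\ang{A^k\xi,\nabla_k\xi} \end{equation}
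to the second variation, with $V$ symmetric and $A^k$ arbitrary. By unique continuation, a positive $V$ moves every eigenvalue strictly, which proves (i).

Conformal factors produce arbitrary normal forces near a free point. A combination of $\G(\cdot,p)$ and its derivatives in $p$ cannot vanish on an open set, which gives (ii); for a double cover we argue on the quotient. Embeddedness then follows from Sard's theorem, as $n\ge5$.

For (iii), let $\xi_\alpha$ run over the fields $\G(\cdot,p)e$, with $e$ in a basis of the normal space, and over their derivatives in $p$ at $p=y_0$. The variation of each entry is a fixed multiple of the bilinear form \eqref{variation} on two of these fields. If the differential were not onto, there would be a nonzero symmetric matrix $m_{\alpha\beta}$, vanishing when $\alpha$ and $\beta$ belong to the same point, such that
\[ \sum m_{\alpha\beta}\,\xi_\alpha\otimes\nabla\xi_\beta=0 \]
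at all free points, hence away from the marked ones. On a double cover one adds the antipodal translate, which is smooth near the marked points.

Fix $p\ne y_0$ and, for $\alpha$ belonging to $p$, set $\sigma_\alpha:=\sum_\beta m_{\alpha\beta}\xi_\beta$. These are smooth near $p$, and so is $\sum_\alpha(\xi_\alpha\otimes\nabla\sigma_\alpha+\sigma_\alpha\otimes\nabla\xi_\alpha)$. Suppose that the lowest vanishing order $k$ of the $\sigma_\alpha$ at $p$ is finite. Then this sum has a nonzero leading term of order $1/r$ if $k=0$, and $r^{k-1}\log r$ if $k\ge1$, contradicting smoothness. So $\sigma_\alpha=0$ by unique continuation. The $\xi_\beta$ are independent, hence $m=0$.
\end{proof}

\begin{lemma}[a separated Coulomb equilibrium]\label{coulomb}
Let $L=\nabla^*\nabla-V$ be self-adjoint and invertible on a Euclidean vector bundle over a closed surface, and assume that it has a negative eigenvalue. For $N$ large there are points $x_1,\dots,x_N$, at mutual distance at least $cN^{-1/2}/\log N$, unit vectors $e_i$ and a number $\ell\in[cN,CN\log N]$ such that $s_i:=-\sum_{k\ne i}\G(\cdot,x_k)e_k$ satisfies
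\[ s_i(x_i)=(\ell+O(\log N))e_i,\qquad\ang{\nabla s_i(x_i),e_i}=0. \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{coulomb}]
Put $\kappa:=N^{-10}$ and minimize $\mathcal E:=\sum_{i\ne k}\ang{e_i,\G(x_i,x_k)e_k}$ among configurations with mutual distances at least $\kappa$. Varying one particle shows that $s_i(x_i)=\ell_ie_i$, where $\ell_i$ is the maximum of $|s_i|$ outside the disks $B_\kappa(x_k)$, $k\ne i$. Clearly $\ell_i\le CN\log N$.

Let $\phi$ be a negative eigensection. Sample the points independently with density proportional to $|\phi|$, and take $e_i=\phi/|\phi|$. The expected energy is at most $-cN^2$, and the constraint fails with probability $O(N^2\kappa^2)$. As $\G\in L^2$, this gives $\min\mathcal E\le-cN^2$.

Let $\mu_k$ be $e_k$ times a bump function of unit mass and radius $\kappa^2$ at $x_k$, and let $\mu:=\sum\mu_k$. Then $\mathcal E=\ang{\mu,\G\mu}+O(N\log N)$. So $\mu$ has a component of size at least $cN$ in the finite-dimensional negative space of $L$. The same holds for each $s_i$, whence $\ell_i\ge cN$.

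Fix $i$ and set $\bar s:=-\G\sum_{k\ne i}\mu_k$. We have $|\bar s|\le CN\log N$ everywhere, and $\bar s=s_i+O(N\kappa)$ outside the disks $B_\kappa(x_k)$. On $\supp\mu_k$ we have $\bar s=\ell_ke_k+O(\log N)$. Therefore
\[ \Delta|\bar s|^2\ge cN\sum_{k\ne i}|\mu_k|-CN^2\log^2N. \]
Take the disk of radius $R:=N^{-1/2}/\log N$ about $x_i$, in an isothermal coordinate. By the maximality of $\ell_i$, the mean of $|\bar s|^2$ on it exceeds $|\bar s(x_i)|^2$ by at most $o(1)$. Green's formula then gives, for every $k\ne i$,
\[ cN\Big(\log\frac R{|x_i-x_k|}-C\Big)\le CR^2N^2\log^2N+o(1)\le CN. \]
This is the separation. In particular $x_i$ is an interior maximum of $|s_i|$, so $\ang{\nabla s_i(x_i),e_i}=0$. Finally, at distance $2\kappa$ from $x_i$ we have $|s_k|=\ell_i+O(\log N)$. Hence $\ell_k\ge\ell_i-C\log N$ for all $i,k$, and we take $\ell:=\ell_1$.
\end{proof}

\end{document}
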